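\documentclass{amsart}
\usepackage{amssymb}
\usepackage[linktocpage=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{TheoA}{Theorem A}
\newtheorem*{TheoB}{Theorem B}
\newtheorem*{CorA}{Corollary A1}
\newtheorem*{CorAA}{Corollary A2}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\Hh}{\mathrm{H}}
\newcommand{\Nn}{\mathrm{N}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fj}{\mathfrak{i}}
\DeclareMathOperator{\Ad}{Ad}
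\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Idempotent multipliers without smoothness]{Idempotent Fourier multipliers on Lie groups without smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Parcet, de la Salle and Tablate proved that a $\mathcal C^1$-domain in a Lie group can define a completely bounded Fourier $L_p$-multiplier, $p\neq2$, only if its boundary consists of cosets of codimension $1$ subgroups. We prove rigidity with no assumption on the set. Let $\Nn$ be the connected normal subgroup cut out by all subalgebras of codimension $1$. For $p$ outside $[10/9,10]$, every measurable idempotent symbol is $\Nn$-invariant, and on unimodular groups complete boundedness is not needed. Hence a simply connected Lie group has a nontrivial idempotent $L_p$-multiplier if and only if it acts nontrivially on the line. For each $p\neq 2$, all but finitely many simple Lie algebras admit no such multiplier at all. For sets of finite perimeter we obtain $\Nn$-invariance on every Lie group and for every $p\neq2$.
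\end{abstract}

\maketitle

\section*{Introduction}

Let $\G$ be a connected Lie group and $\cL\G$ its von Neumann algebra. An idempotent Fourier multiplier on $L_p(\cL\G)$ is a bounded projection onto the elements with frequencies in a measurable set $\Omega\subset\G$. Every set gives such a projection when $p=2$. When $p=1$ or $\infty$ symbols are continuous, and only the trivial sets remain. The intermediate case is a classical problem already for $\G=\R^n$. Half-spaces are admissible, while Fefferman \cite{Fe} showed that balls are not if $n \ge 2$.

Parcet, de la Salle and Tablate \cite{PST} solved the local problem for smooth domains in all Lie groups. They proved that a $\mathcal C^1$-domain is locally a completely bounded multiplier for some $p\neq2$ exactly when its boundary is locally a coset of a subgroup of codimension $1$. Their proof follows the normal vector along a connected piece of the boundary and feeds the resulting arc of directions into Fefferman's construction.

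This leaves open which Lie groups have idempotent multipliers. A symbol is only an element of $L_\infty(\G)$, and there is no reason for it to have a normal vector anywhere. Littlewood-Paley theory already produces admissible subsets of $\R$ with infinitely many accumulation points in their boundary. For arbitrary measurable sets, the closest result we know is Euclidean: by a theorem of Lebedev and Olevskii \cite{LO}, $\Omega$ agrees almost everywhere with an open set. On noncommutative groups, regularity theorems for general symbols have relied on rotational symmetry \cite{LdlS,PRS,dlS}. None of these results excludes a fractal idempotent on $\SO(3)$ or on $\SL_n(\R)$.

Our main result needs neither regularity nor symmetry. Let $\fg$ be the Lie algebra of $\G$ and set
\[
\fn=\fn(\fg)=\bigcap\big\{\fh : \fh \mbox{ is a subalgebra of codimension $1$ in } \fg\big\},
\]
with $\fn=\fg$ if there are no such subalgebras. This is an ideal, studied by Hofmann \cite{Ho}. Let $\Nn$ be the corresponding connected normal subgroup. We say that $\Omega$ is $\Nn$-invariant when $n\Omega$ and $\Omega$ differ by a null set for each $n\in\Nn$. Write $p^*=\max\{p,\frac{p}{p-1}\}$.

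\begin{TheoA}
Let $\G$ be a connected Lie group and let $1<p<\infty$ satisfy $p^*>10$. If $\Omega\subset\G$ is measurable and $\chi_\Omega$ is a completely bounded Fourier $L_p$-multiplier, then $\Omega$ is $\Nn$-invariant. Moreover:
\begin{enumerate}
\item If $\G$ is unimodular, it suffices that the multiplier be bounded.
\item It suffices that $p^*>6$ if $\G$ is solvable, and that $p^*>4$ if $\G$ is nilpotent.
\end{enumerate}
\end{TheoA}

By Lie's classification of actions on the line, $\fg/\fn$ embeds in a product of copies of $\R$, of the affine algebra and of $\mathfrak{sl}_2(\R)$. Thus the three models found in \cite{PST} support all measurable idempotents, and not just the smooth ones. For instance, an idempotent on a nilpotent group factors through the abelianization. Together with the examples in \cite{PST}, Theorem A answers the existence question and shows that $\Nn$ cannot be enlarged.

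\begin{CorA}
Let $\G$ be a simply connected Lie group and $p^*>10$. Then $\G$ has a completely bounded idempotent Fourier $L_p$-multiplier other than $0$ and the identity if and only if it has a nontrivial smooth action on $\R$. Furthermore, $\Nn$ is the largest connected Lie subgroup leaving invariant the symbols of all these multipliers.
\end{CorA}

For simple groups the admissible range of exponents grows with the dimension, and it eventually reaches any given $p\neq 2$.

\begin{CorAA}
Let $\G$ be a connected simple Lie group. The only bounded idempotent Fourier multipliers on $L_p(\cL\G)$ are $0$ and the identity in each of these cases:
\begin{itemize}
\item[i)] $\G$ is not locally isomorphic to $\SL_2(\R)$ and $p^*>10$.
\item[ii)] $\G=\SL_n(\R)$ or $\SU(n)$ with $n\ge3$, and $p^*>2+\frac{2}{n-2}$.
\item[iii)] $p\neq2$ and $\dim\G$ exceeds a constant depending only on $p$.
\end{itemize}
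\end{CorAA}

The proof of Theorem A does not use Kakeya sets. It uses only that convolution by $\chi_\Omega$ lies locally in a Schatten class $S_q$ with $q$ close to $1$. We test this operator against a measure carried by a measurable graph, which selects the worst oscillation of the symbol on each orbit of a one-parameter subgroup. On a few model groups, all such measures have Fourier decay. This forces the symbol to be continuous along almost every orbit, so an indicator function must be constant there. A restriction and quotient argument then reduces every Lie group to the models. The idea that large representations force regularity of multipliers comes from Lafforgue and de la Salle \cite{LdlS}. The hardest model is $\SU(2)$, where we use the fractal restriction theorem of Du and Zhang \cite{DZ}. This is the source of the number $10$.

Theorem A falls short of the full range $p\neq2$. We do not know whether small groups such as $\SO(3)$ have nontrivial idempotents for $p$ near $2$, and Remark \ref{rem:sharp} shows that the Schatten condition alone cannot decide this. Our second result covers every $p\neq 2$ and shows that any counterexample must have infinite perimeter.

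\begin{TheoB}
Let $\G$ be a connected Lie group of dimension $d$ and $p\in(1,\infty)\setminus\{2\}$. Let $\Omega\subset\G$ have locally finite perimeter, and assume that $\chi_\Omega$ is a completely bounded Fourier $L_p$-multiplier. Then, at $\cH^{d-1}$-almost every point of the reduced boundary, the tangent hyperplane is a translate of a subalgebra of $\fg$. In particular, $\Omega$ is $\Nn$-invariant.
\end{TheoB}

This applies to all Lipschitz domains. The difficulty is that their normals can range over a totally disconnected set, to which the argument of \cite{PST} does not apply. We replace connectedness by a dimension count. Boundedness forces the set of left-trivialized normals to have dimension less than $1$, and the same holds on the right. On the other hand, if the tangent hyperplanes are not subalgebras, these two dimensions add up to at least $2$.

Both proofs are local, so it is enough that $\chi_\Omega$ be a completely bounded multiplier locally at every point, in the sense of \cite{PST}. Section \ref{sec:A} proves Theorem A and its corollaries, and Section \ref{sec:B} proves Theorem B. The two sections are independent. We follow \cite{PST} for the definitions of Fourier and Schur multipliers, and we quote that paper with the numbering of its December 2023 preprint.

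\section{Measurable idempotents}\label{sec:A}

In this section $2<p<\infty$ and $q=p/(p-1)$. Lie groups carry a left Haar measure, with modular function $\Delta$ and left regular representation $\lambda$. An element $X\in\fg$ acts on distributions by $Xm(g)=\frac{d}{dt}m(\exp(tX)g)|_{t=0}$. We identify a kernel with its integral operator, and we choose Borel representatives of measurable functions.

\subsection{Schatten kernels}

We need two elementary facts.

\begin{lem}\label{lem:kernels}
Let all measure spaces below be finite and all kernels bounded.
\begin{enumerate}
\item Let $K$ be a kernel on $E\times F$. Let $\alpha:E'\to E$ and $\beta:F'\to F$ be measurable maps whose image measures have densities $u$ and $v$. Then $K(\alpha(\cdot),\beta(\cdot))$ and $u^{1/2}Kv^{1/2}$ have the same $S_q$-norm.
\item If a kernel $K$ on $(A\times E)\times(B\times F)$ belongs to $S_q$, then the kernel $K((a,\cdot),(b,\cdot))$ on $E\times F$ belongs to $S_q$ for almost every $(a,b) \in A \times B$.
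\end{enumerate}
\end{lem}

\begin{proof}
The map $\xi\mapsto(u^{-1/2}\xi)\circ\alpha$ is an isometry from $L_2(\{u>0\})$ into $L_2(E')$, and likewise for $\beta$. These isometries carry one operator in (1) to the other. For (2), the map sending $K$ to its family of slices is an isometry $S_2\to L_2(A\times B;S_2)$. On rank one operators, Cauchy-Schwarz shows that it maps $S_1$ to $L_1(A\times B;S_1)$ with norm at most $(|A||B|)^{1/2}$. By interpolation it maps $S_q$ to $L_q(A\times B;S_q)$.
\end{proof}

\begin{defn}
A function $m\in L_\infty(\G)$ is \emph{of class $S_q$ at $g_0$} if there are $x_0,y_0$ with $x_0y_0^{-1}=g_0$ and relatively compact open neighbourhoods $V,W$ of $x_0,y_0$ such that the kernel $K_m(x,y)=m(xy^{-1})$ on $V\times W$ belongs to $S_q$.
\end{defn}

Since $K_m(xa,ya)=K_m(x,y)$ and right translations only rescale Haar measure, the choice of $(x_0,y_0)$ is irrelevant. The condition is open in $g_0$ and depends only on the germ of $m$ at $g_0$. It is preserved by left and right translations and by local isomorphisms.

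\begin{lem}\label{lem:class}
Assume that $\chi_\Omega$ is a completely bounded Fourier multiplier on $L_p(\cL\G)$ or $L_q(\cL\G)$, or merely a bounded one if $\G$ is unimodular. Then $\chi_\Omega$ is of class $S_q$ at every point.
\end{lem}

\begin{proof}
By duality we may work with the exponent $q$. In the completely bounded case, \cite[Theorem 2.1]{PST} shows that $K_{\chi_\Omega}$ is a Schur $S_q$-multiplier on some $V\times W$ with $g_0\in VW^{-1}$. Shrink $V,W$ to be relatively compact and apply the multiplier to the rank one kernel $\chi_V\otimes\chi_W$.

If $\G$ is unimodular, let $V,W$ be relatively compact and choose $\varphi\in\mathcal C_c(\G)*\mathcal C_c(\G)$ equal to $1$ on $VW^{-1}$. Then $\lambda(\varphi)\in L_q(\cL\G)$, so $\lambda(\chi_\Omega\varphi)\in L_q(\cL\G)$. The compression $z\mapsto\chi_Vz\chi_W$ maps $L_q(\cL\G)$ to $S_q$, see the proof of \cite[Lemma 2.5]{PST}. It sends $\lambda(\chi_\Omega\varphi)$ to the kernel $K_{\chi_\Omega}$ on $V\times W$.
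\end{proof}

\subsection{The ideal of invariant directions}

Let $\fj_q(\fg)$ be the set of $X\in\fg$ with the following property: every $\{0,1\}$-valued function $m$ of class $S_q$ at $e$ satisfies $Xm=0$ in some neighbourhood of $e$. This set depends only on $\fg$. It is a linear subspace invariant under $\Ad$, hence an ideal. By right translation, if $X\in\fj_q(\fg)$ and a $\{0,1\}$-valued $m$ is of class $S_q$ at every point of an open set $O$, then $Xm=0$ in $O$. Our goal is to prove that $\fn(\fg)\subset\fj_q(\fg)$.

\begin{prop}\label{prop:functor}
Let $\fg$ be a real Lie algebra.
\begin{enumerate}
\item If $\fh$ is a subalgebra of $\fg$, then $\fj_q(\fh)\subset\fj_q(\fg)$.
\item The quotient $\overline\fg=\fg/\fj_q(\fg)$ satisfies $\fj_q(\overline\fg)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $\iota:\Hh\to\G$ integrate the inclusion and let $X\in\fj_q(\fh)$. Let $m$ be $\{0,1\}$-valued with $K_m\in S_q$ on $V_0\times V_0$, for a neighbourhood $V_0$ of $e$. Choose relatively compact open neighbourhoods $V\subset\G$ and $U\subset\Hh$ of the identity with $V\iota(U)\subset V_0$. The image of the measure on $V\times U$ under $(x,h)\mapsto x\iota(h)$ has bounded density. By Lemma \ref{lem:kernels}(1), the kernel
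\[
\big((x,h),(y,k)\big)\mapsto m\big(x\iota(hk^{-1})y^{-1}\big)
\]
belongs to $S_q$. By Lemma \ref{lem:kernels}(2), for almost every $(x,y)\in V\times V$ the function $h\mapsto m(x\iota(h)y^{-1})$ is of class $S_q$ at every point of $U$. It is therefore annihilated by $X$ in $U$.

Fix a small $t$. By Fubini's theorem, for almost every $(x,h)$ near $(e,e)$ we get
\[
m\big(x\exp(tX)x^{-1}g\big)=m(g)\quad\mbox{for almost every } g\in x\iota(h)V^{-1}.
\]
Let $(x,h)\to(e,e)$ along such pairs. Translations are continuous in $L_1^{\mathrm{loc}}$, so $m(\exp(tX)g)=m(g)$ almost everywhere on $V^{-1}$. Hence $Xm=0$ near $e$.

(2) Let $\rho:\G\to\overline\G$ integrate the quotient map, and let $m$ be $\{0,1\}$-valued and of class $S_q$ at $e$. The vector fields of $\fj_q(\fg)$ span $\ker d\rho$ and annihilate $m$ near $e$. Thus $m=\overline m\circ\rho$ near $e$, for some $\{0,1\}$-valued $\overline m$. If $V$ is a small neighbourhood of $e$, the image under $\rho$ of the measure on $V$ has a density bounded below near $e$. By Lemma \ref{lem:kernels}(1), $\overline m$ is of class $S_q$ at $e$. Now let $X\in\fg$ project to $\overline X\in\fj_q(\overline\fg)$. Then $Xm=(\overline X\overline m)\circ\rho=0$ near $e$. As $m$ was arbitrary, $X\in\fj_q(\fg)$ and $\overline X=0$.
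\end{proof}

\subsection{Fourier decay implies continuity along orbits}

Let $\Hh$ be a Lie group of dimension $M$ and $0\neq X\in\fh$. Fix a smooth function $\phi$ supported in $(-1,1)$, with integral $1$ and vanishing moments of orders $1,\dots,M$. Set $\phi_h=h^{-1}\phi(\cdot/h)$, $\psi=\phi_{1/2}-\phi$ and $\psi_h=h^{-1}\psi(\cdot/h)=\phi_{h/2}-\phi_h$. Then
\begin{equation}\label{eq:psi}
|\widehat\psi(s)|\le C\min\{1,|s|\}^M,\qquad\mbox{where }\ \widehat\psi(s)=\int\psi(t)e^{ist}dt.
\end{equation}
A \emph{flow box} for $X$ is a chart $\Phi(t,y)=\exp(tX)\gamma(y)$, defined in a neighbourhood of the closure of $(-2a,2a)\times B$. Here $B$ is a ball or a cube centered at $0$ in $\R^{M-1}$ and $\gamma(0)=e$. Left Haar measure reads $dt\,d\omega(y)$ in this chart, where $\omega$ has a smooth positive density. Given measurable functions $z:B\to[-a,a]$ and $c:B\to\mathbf C$ with $|c|\le1$, define
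\[
\nu=\int_Bc(y)\,\delta_{\Phi(z(y),y)}\,d\omega(y),\qquad f_h(\Phi(t,y))=c(y)\psi_h(t-z(y))\quad(0<h\le a),
\]
with $f_h=0$ outside the box. We call $\nu$ a \emph{graph measure}. We have $\|f_h\|_2\le Ch^{-1/2}$, and every unitary representation $\pi$ satisfies
\begin{equation}\label{eq:factor}
\pi(f_h)=\pi_X(\psi_h)\pi(\nu),\qquad\mbox{where }\ \pi_X(\psi_h)=\int\psi_h(t)\pi(\exp tX)\,dt.
\end{equation}
We say that $X$ \emph{has decay $\sigma$} if, for some flow box, $\|\lambda(f_h)\|\le Ch^\sigma$ with $C$ independent of $h$, $z$ and $c$. The same estimate then holds in all smaller boxes.

\begin{prop}\label{prop:criterion}
Assume that $X$ has decay $\sigma>0$ and $p>2+1/\sigma$. Let $m$ be of class $S_q$ at $e$. Then, in a small flow box, $t\mapsto m(\Phi(t,y))$ agrees almost everywhere on $[-a,a]$ with a continuous function, for almost every $y$. In particular, $X\in\fj_q(\fh)$.
\end{prop}

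\begin{proof}
Choose relatively compact neighbourhoods $V,W,O$ of $e$ with $OW\subset V$ and $K_m\in S_q$ on $V\times W$. Let $f$ be bounded and supported in $O$. The operator $T=\chi_V\lambda(f)\chi_W$ has kernel $T(x,y)=f(xy^{-1})\Delta(y)^{-1}$ on $V\times W$, and
\[
|W|\int mf=\iint_{V\times W}K_m(x,y)T(x,y)\,dx\,dy .
\]
H\"older's inequality and $\|T\|_{S_p}\le\|T\|_{S_2}^{2/p}\|T\|^{1-2/p}$ give
\begin{equation}\label{eq:test}
\Big|\int mf\Big|\le C\|f\|_2^{2/p}\|\lambda(f)\|^{1-2/p}.
\end{equation}

Take a flow box inside $O$ and put $b_h(z,y)=\int m(\Phi(t,y))\psi_h(t-z)\,dt$. This is continuous in $z$. Using a countable dense set of values of $z$, choose measurably $z(y)\in[-a,a]$ and a unimodular $c(y)$ such that
\[
c(y)\,b_h(z(y),y)\ge\tfrac12\sup_{|z|\le a}|b_h(z,y)|.
\]
Applying \eqref{eq:test} to the corresponding $f_h$, we obtain
\[
\int_B\sup_{|z|\le a}|b_h(z,y)|\,d\omega(y)\le Ch^{-\frac1p+\sigma(1-\frac2p)}.
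\]
The exponent is positive because $\sigma(p-2)>1$. So the left side is summable over $h=2^{-j}a$. Recall that $\psi_h=\phi_{h/2}-\phi_h$. It follows that, for almost every $y$, the continuous functions $z\mapsto\int m(\Phi(t,y))\phi_h(t-z)dt$ converge uniformly on $[-a,a]$ along this sequence. Their limit equals $m(\Phi(z,y))$ almost everywhere. If $m$ is $\{0,1\}$-valued, the limit is constant, so $Xm=0$ near $e$.
\end{proof}

\subsection{The model groups}

For a real $2\times2$ matrix $A$, let $\Hh_A=\R^2\rtimes\R$ have the product $(w,s)(w',s')=(w+e^{sA}w',s+s')$, and let $\fh_A$ be its Lie algebra. We call $\fh_A$ \emph{twisted} when $A$ is not diagonalizable over $\R$. If $A\neq0$ is nilpotent, this is the $3$-dimensional Heisenberg algebra.

\begin{prop}\label{prop:models}
The Lie algebra of each of the following groups has a nonzero element with decay $\sigma$:
\begin{enumerate}
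\item the Heisenberg group of dimension $2k+1$, with $\sigma=k/2$;
\item the group $\Hh_A$ when $\fh_A$ is twisted, with $\sigma=1/4$;
\item a compact simple group of rank $l\ge2$, with $\sigma=(l-1)/2$;
\item the group $\SU(2)$, with any $\sigma<1/8$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of \emph{(1)}]
Write the product as $(u,v,t)(u',v',t')=(u+u',v+v',t+t'+u\cdot v')$ with $u,v\in\R^k$. Let $X$ generate the center and take $\Phi(t,(u,v))=(u,v,t)$. The regular representation is a direct integral of multiples of the representations
\[
\pi_s(u,v,t)\varphi(r)=e^{is(t+r\cdot v)}\varphi(r+u)\qquad(s\neq0)
\]
on $L_2(\R^k)$. The kernel of $\pi_s(f_h)$ at $(r,r+u)$ is $\widehat\psi(hs)\int c(u,v)e^{isz(u,v)}e^{isr\cdot v}dv$. By Plancherel's theorem and \eqref{eq:psi},
\[
\|\pi_s(f_h)\|_{S_2}^2\le C|\widehat\psi(hs)|^2|s|^{-k}\le Ch^k. \qedhere
\]
\end{proof}

\begin{proof}[Proof of \emph{(2)}]
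The argument is the one used for the Schr\"odinger maximal function in dimension one \cite{KR} and for circular averages of measures \cite{Ma}. There are two cases. In the \emph{Jordan case} we choose coordinates with $Ae_1=\alpha e_1+e_2$ and $Ae_2=\alpha e_2$. In the \emph{spiral case} $A$ has no real eigenvalue. In both cases let $X=e_2$ and $\Phi(t,(w_1,s))=((w_1,t),s)$, with $|w_1|,|s|<1$. Haar measure is $e^{-s\tr A}dw\,ds$.

The regular representation is the direct integral over $\xi\in\R^2$ of
\[
\pi_\xi(w,s)\varphi(r)=e^{i\langle\xi,e^{-rA}w\rangle}\varphi(r-s),\qquad\varphi\in L_2(\R).
\]
Thus $\pi_\xi(f_h)\varphi(r)=\int_{-1}^1k_\xi(r,s)\varphi(r-s)\,ds$, where
\[
k_\xi(r,s)=e^{-s\tr A}\,\widehat\psi\big(h\langle\xi,e^{-rA}e_2\rangle\big)\int_{-1}^1c(w_1,s)\,e^{i\langle\xi,e^{-rA}(w_1,z(w_1,s))\rangle}dw_1 .
\]
Apply Cauchy-Schwarz on each unit interval in $r$, and note that translating $r$ amounts to changing $\xi$. This gives
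\begin{equation}\label{eq:blocks}
\|\lambda(f_h)\|^2\le C\sup_{\xi}\sup_{|s|<1}\int_0^1|k_\xi(r,s)|^2dr.
\end{equation}
Put $R=|\xi_2|$ in the Jordan case and $R=|\xi|$ in the spiral case. For $r\in[0,1]$, the factor $\widehat\psi$ in $k_\xi$ is at most $C\min\{1,hR\}$. We claim that for every $w\in\R^2$ the phase $\theta(r)=\langle\xi,e^{-rA}w\rangle$ satisfies
\begin{equation}\label{eq:vdc}
\Big|\int_0^1e^{i\theta(r)}dr\Big|\le C(R|w_1|)^{-1/2}.
\end{equation}
Granting this, expand the square in \eqref{eq:blocks} and integrate first in $r$. Since $|w_1-w_1'|^{-1/2}$ is integrable on $[-1,1]^2$, we get
\[
\|\lambda(f_h)\|^2\le C\sup_{R>0}\min\{1,hR\}^2R^{-1/2}\le Ch^{1/2}.
\]

To prove \eqref{eq:vdc}, let $L=\min_{[0,1]}(|\theta'|+|\theta''|)$. In the Jordan case
\[
\theta'+\alpha\theta=-e^{-\alpha r}\xi_2w_1\quad\mbox{and}\quad\theta''+\alpha\theta'=\alpha e^{-\alpha r}\xi_2w_1.
\]
Using the first identity if $\alpha=0$ and the second otherwise, we find $L\gtrsim R|w_1|$. In the spiral case, $Aw$ and $A^2w$ are linearly independent for all $w\neq0$, so $L\gtrsim|\xi||w|$ by compactness. Moreover, $\theta'$ solves a fixed linear differential equation of order $2$, so $\|\theta'\|_{\mathcal C^2[0,1]}\le CL$. Hence $[0,1]$ splits into a bounded number of intervals, on each of which $|\theta'|\ge L/4$ or $|\theta''|\ge L/4$. Integration by parts in the first case and van der Corput's lemma in the second bound the integral by $C(L^{-1}+L^{-1/2})$. The integral is also at most $1$, and \eqref{eq:vdc} follows.
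\end{proof}

\begin{proof}[Proof of \emph{(3)}]
Take any $X\neq0$ and any flow box. Let $\pi$ be irreducible, of dimension $d_\pi$, and let $|\pi|$ be the norm of its highest weight. The eigenvalues of $d\pi(X)$ have modulus at most $C|\pi|$, so \eqref{eq:psi} gives $\|\pi_X(\psi_h)\|\le C\min\{1,h|\pi|\}^M$. By \eqref{eq:factor}, decay $\sigma\le M$ will follow from the estimate
\begin{equation}\label{eq:compact}
\|\pi(\nu)\|\le C|\pi|^{-\sigma}
\end{equation}
for all graph measures $\nu$ and all nontrivial irreducible $\pi$.

Let $h=\varepsilon/|\pi|$, with $\varepsilon>0$ a constant so small that $h \le a$ and $\|\pi_X(\phi_h)-1\|\le\frac12$. We have $\pi_X(\phi_h)\pi(\nu)=\pi(f)$, where $f(\Phi(t,y))=c(y)\phi_h(t-z(y))$. The Plancherel formula yields
\[
\|\pi(\nu)\|^2\le4\|\pi(f)\|_{S_2}^2\le4d_\pi^{-1}\|f\|_2^2\le C|\pi|/d_\pi .
\]
Some simple root has scalar product $\gtrsim|\pi|$ with the highest weight. It occurs in at least $l$ positive roots, namely the sums along the paths which start from it in the Dynkin diagram. Weyl's dimension formula then gives $d_\pi\gtrsim|\pi|^l$. This proves \eqref{eq:compact} with $\sigma=(l-1)/2$.
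\end{proof}

The last argument gives no decay in rank $1$. There we use the following case of a theorem of Du and Zhang \cite[Theorem 2.8]{DZ}, whose exponent for $\alpha$-dimensional measures on $\R^n$ is $\alpha(n-1)/n$. \emph{Let $\mu$ be a measure supported in the closed unit ball of $\R^4$, with $|\mu|(B(x,r))\le r^3$ for all $x$ and $r$. Then, for all $\varepsilon>0$ and $R\ge1$,}
\begin{equation}\label{eq:DZ}
\int_{\mathbf S^3}|\widehat\mu(R\theta)|^2d\theta\le C_\varepsilon R^{-\frac94+\varepsilon},\qquad\mbox{where }\ \widehat\mu(\xi)=\int e^{-i\langle\xi,x\rangle}d\mu(x).
\end{equation}
The theorem is stated for positive measures, and complex ones are combinations of four of those.

\begin{proof}[Proof of Proposition \emph{\ref{prop:models}(4)}]
As above, it suffices to prove \eqref{eq:compact}. Identify $\SU(2)$ with $\mathbf S^3\subset\R^4$. Every graph measure satisfies $|\nu|(B(x,r))\le Cr^2$, because $\Phi^{-1}$ is Lipschitz. Let $\pi_\ell$ be the irreducible representation of dimension $\ell+1$, and let $Y=\langle\pi_\ell(\cdot)\xi,\eta\rangle$ with $\xi,\eta$ unit vectors. Then $Y$ is a spherical harmonic of degree $\ell$ and $\|Y\|_2\le C\ell^{-1/2}$. For $x\in\mathbf S^3$ and $\rho>0$, Bochner's identity reads
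\[
\int_{\mathbf S^3}e^{-i\rho\langle x,\theta\rangle}Y(\theta)\,d\theta=(2\pi)^2(-i)^\ell\rho^{-1}J_{\ell+1}(\rho)Y(x).
\]
Put $R=4(\ell+1)$ and define a measure $\mu$ on $\R^4$ by
\[
\int F\,d\mu=\int_{1/2}^1\sgn J_{\ell+1}(Rs)\int F(sx)\,d\nu(x)\,ds .
\]
It satisfies $|\mu|(B(x,r))\le Cr^3$, and
\[
\Big|\int_{\mathbf S^3}\widehat\mu(R\theta)Y(\theta)\,d\theta\Big|=(2\pi)^2\Big(\int_{1/2}^1\frac{|J_{\ell+1}(Rs)|}{Rs}\,ds\Big)\Big|\int Yd\nu\Big| .
\]
Debye's asymptotic formula \cite[\S8.41]{Wa} says that, uniformly for $2\le x\le4$,
\[
J_n(nx)=\Big(\frac{2}{\pi n\sqrt{x^2-1}}\Big)^{\frac12}\Big[\cos\Big(n\sqrt{x^2-1}-n\arccos\frac1x-\frac\pi4\Big)+O\Big(\frac1n\Big)\Big].
\]
So the integral in $s$ above is $\gtrsim R^{-3/2}$. Cauchy-Schwarz and \eqref{eq:DZ} now give
\[
\Big|\int Yd\nu\Big|\le C_\varepsilon R^{\frac32}R^{-\frac98+\varepsilon}\ell^{-\frac12}\le C_\varepsilon'\ell^{-\frac18+\varepsilon}.
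\]
Taking the supremum over $\xi$ and $\eta$ proves \eqref{eq:compact} for every $\sigma<1/8$.
\end{proof}

\subsection{Proof of Theorem A: Reduction to the models}

The structure of $\fg/\fn$ is known from Hofmann's work \cite{Ho}. We need a version in terms of forbidden subalgebras, and we include its proof.

\begin{lem}\label{lem:algebra}
If $\fg$ contains neither $\mathfrak{su}(2)$ nor a twisted $\fh_A$, then $\fn(\fg)=0$.
\end{lem}

\begin{proof}
We begin with two observations. First, if $Y$ normalizes an abelian subalgebra $\mathfrak a$, then $\ad Y$ is diagonalizable over $\R$ on $\mathfrak a$. Otherwise $\mathfrak a$ has an invariant plane on which $\ad Y$ is not diagonalizable, and this plane spans a twisted subalgebra with $Y$. Second, nilpotent subalgebras are abelian. Otherwise we could take $Y$ in the second center and $X$ with $[X,Y]\neq0$, and then $\ad X$ would be a nonzero nilpotent map on the abelian plane spanned by $Y$ and $[X,Y]$.

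Let $\fg=\mathfrak s\ltimes\mathfrak r$ be a Levi decomposition. Every real simple Lie algebra other than $\mathfrak{sl}_2(\R)$ has a nonabelian maximal compact subalgebra, and so contains $\mathfrak{su}(2)$. Thus $\mathfrak s$ is a sum of copies of $\mathfrak{sl}_2(\R)$. The ideal $\mathfrak a=[\fg,\mathfrak r]$ is nilpotent, hence abelian. The nilpotent elements of $\mathfrak s$ act on $\mathfrak a$ by maps that are both nilpotent and diagonalizable. As these elements span $\mathfrak s$, we get $[\mathfrak s,\mathfrak a]=0$. Also $\mathfrak s$ acts trivially on $\mathfrak r/\mathfrak a$, so $[\mathfrak s,\mathfrak r]=0$ by complete reducibility.

Let $\mathfrak c$ be a Cartan subalgebra of $\mathfrak r$, which is abelian by the second observation. In the Fitting decomposition $\mathfrak r=\mathfrak c\oplus\mathfrak b$ we have $\mathfrak b=[\mathfrak c,\mathfrak b]\subset\mathfrak a$. So $\mathfrak b$ is abelian, and it has a basis $b_1,\dots,b_k$ of common eigenvectors for $\mathfrak c$. The hyperplanes $\mathfrak c\oplus\operatorname{span}\{b_j:j\neq i\}$ and the hyperplanes containing $\mathfrak b$ are subalgebras of $\mathfrak r$, and their intersection is $0$. The Borel subalgebras of $\mathfrak{sl}_2(\R)$ also have intersection $0$. Taking preimages under the projections of $\fg$ onto its summands gives $\fn(\fg)=0$.
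\end{proof}

\begin{thm}\label{thm:kernel}
We have $\fn(\fg)\subset\fj_q(\fg)$ whenever $p>10$. The same holds for $p>6$ if $\fg$ is solvable, and for $p>4$ if $\fg$ is nilpotent.
\end{thm}

\begin{proof}
Let $\overline\fg=\fg/\fj_q(\fg)$. By Proposition \ref{prop:functor}, every subalgebra $\fh$ of $\overline\fg$ satisfies $\fj_q(\fh)=0$. Propositions \ref{prop:criterion} and \ref{prop:models} show that $\fj_q(\fh)\neq0$ for $\mathfrak{su}(2)$ if $p>10$, for twisted $\fh_A$ if $p>6$, and for the $3$-dimensional Heisenberg algebra if $p>4$. A solvable algebra does not contain $\mathfrak{su}(2)$, and the twisted subalgebras of a nilpotent algebra are Heisenberg algebras. So in all three cases Lemma \ref{lem:algebra} applies to $\overline\fg$. The preimages of the codimension $1$ subalgebras of $\overline\fg$ therefore have intersection $\fj_q(\fg)$.
\end{proof}

\begin{proof}[Proof of Theorem \emph{A}]
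Apply Lemma \ref{lem:class} and Theorem \ref{thm:kernel} with $p^*$ in place of $p$. We get $X\chi_\Omega=0$ on $\G$ for every $X\in\fn$. Hence $\Omega$ is invariant under each $\exp(tX)$, and these elements generate $\Nn$.
\end{proof}

\begin{proof}[Proof of Corollary \emph{A1}]
By \cite[Theorem 2.3]{PST} and its proof, each subalgebra $\fh$ of codimension $1$ is the isotropy algebra of $0$ for a smooth action of $\G$ on $\R$. For any smooth action, the set $\{g:g\cdot0>0\}$ defines a completely bounded Fourier $L_p$-multiplier for all $1<p<\infty$, by \cite[Example 2.8]{PST}. If the action is nontrivial, we may assume that $0$ is not fixed, and then this set is neither null nor conull. Conversely, a nontrivial idempotent forces $\Nn\neq\G$ by Theorem A. So there is a subalgebra of codimension $1$, and hence a nontrivial action.

Finally, if $X\notin\fn$, choose $\fh$ with $X\notin\fh$. Then $\exp(tX)$ moves $0$ for small $t\neq0$, so it does not preserve the corresponding set $\{g:g\cdot0>0\}$.
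\end{proof}

\begin{proof}[Proof of Corollary \emph{A2}]
The group $\G$ is unimodular, so Lemma \ref{lem:class} applies. It suffices to show that the ideal $\fj_q(\fg)$ is nonzero, for $q$ conjugate to $p^*$, since it is then all of $\fg$. By Propositions \ref{prop:functor}(1) and \ref{prop:criterion}, we only need a subalgebra from Proposition \ref{prop:models} with $p^*>2+1/\sigma$. In i) we use $\mathfrak{su}(2)$. In ii) we note that $\mathfrak{su}(n)$ has rank $n-1$ and that $\mathfrak{sl}_n(\R)$ contains the Heisenberg algebra of dimension $2(n-2)+1$. In iii), Cartan's classification shows that a real simple Lie algebra of large dimension contains a compact simple subalgebra of large rank $l$. We can then arrange that $2+2/(l-1)<p^*$.
\end{proof}

\subsection{On the range of exponents}

For Heisenberg groups, the exponent given by Propositions \ref{prop:criterion} and \ref{prop:models} cannot be lowered using the Schatten condition alone.

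\begin{rem}\label{rem:sharp}
In the Heisenberg group of dimension $2k+1$, the indicator of $\{t>0\}$ is not invariant under the center, but it is of class $S_q$ whenever $p<2+2/k$. Indeed, its kernel is $\chi_{t-t''-u\cdot v'>0}$, where $t''=t'-u'\cdot v'$. Expand the Heaviside function in a Fourier series on a large interval. By Lemma \ref{lem:kernels}(1), it is enough to estimate a direct sum $\bigoplus_{n\in\Z}c_nF_n$. Here $|c_n|\le C/|n|$ for $n \neq 0$, and $F_n$ has kernel $e^{-i\kappa nu\cdot v'}$ on a product of two fixed cubes, for a constant $\kappa$. Clearly $\|F_n\|_{S_2}\le C$. Cutting both cubes into subcubes of side about $|n|^{-1/2}$ gives $\|F_n\|_{S_1}\le C|n|^{k/2}$. Therefore
\[
\sum_{n\neq0}|c_n|^q\|F_n\|_{S_q}^q\le C\sum_{n\neq0}|n|^{-q+k(1-q/2)},
\]
which converges when $p<2+2/k$. We do not claim that the exponents $6$ and $10$ are optimal.
\end{rem}

\section{Idempotents of finite perimeter}\label{sec:B}

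In this section $p\in(1,\infty)\setminus\{2\}$ is fixed.

\subsection{Admissible sets of directions}

For $u\in\R^n$, let $H_u$ be the Fourier multiplier on $\R\times\R^n$ whose symbol is the indicator of $\{(\tau,\zeta):\tau+\langle u,\zeta\rangle>0\}$. Let $\cD_n(\Lambda)$ be the family of sets $D\subset\R^n$ such that
\begin{equation}\label{eq:square}
\Big\|\Big(\sum_j|H_{u_j}f_j|^2\Big)^{\frac12}\Big\|_{L_p(\R^{n+1})}\le\Lambda\Big\|\Big(\sum_j|f_j|^2\Big)^{\frac12}\Big\|_{L_p(\R^{n+1})}
\end{equation}
for all finite families $u_j\in D$ and $f_j\in L_2\cap L_p$. The heart of Fefferman's proof \cite{Fe} is that an interval never belongs to $\cD_1(\Lambda)$.

Inequality \eqref{eq:square} passes to limits of the $u_j$, by Fatou's lemma. A linear change of variables shows that $\cD_n(\Lambda)$ is invariant under affine bijections. Applying $(u_1,u')\mapsto(u_1,\varepsilon u')$, letting $\varepsilon\to0$ and testing on tensor products, we see that orthogonal projections onto lines send $\cD_n(\Lambda)$ into $\cD_1(\Lambda)$.

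These properties upgrade Fefferman's theorem to a dimension bound. The proof combines a rescaling argument in the spirit of Furstenberg's microsets \cite{Fu} with Kaufman's proof of Marstrand's projection theorem \cite{Ka}.

\begin{lem}\label{lem:dimension}
There is $\beta<1$, depending only on $n,p$ and $\Lambda$, such that every bounded $D\in\cD_n(\Lambda)$ can be covered by $O(\delta^{-\beta})$ balls of radius $\delta$, as $\delta\to0$.
\end{lem}

\begin{proof}
Let $M_n(k)$ be the largest number of dyadic cubes of side $2^{-k}$ that a set in $\cD_n(\Lambda)$ can meet inside $[0,1)^n$. Affine invariance gives $M_n(k+l)\le M_n(k)M_n(l)$. Hence
\[
s_n=\lim_k\frac1k\log_2M_n(k)=\inf_k\frac1k\log_2M_n(k),
\]
and we have to prove that $s_n<1$. If $s_1=1$, then $M_1(k)=2^k$ for all $k$. Passing to limits would give $[0,1]\in\cD_1(\Lambda)$, which is false. So $s_1<1$.

Let $n\ge2$, assume that $s=s_n\ge1$, and fix $\varepsilon>0$. Then $2^{sk}\le M_n(k)\le C_\varepsilon2^{(s+\varepsilon)k}$ for all $k$. Choose $D\in\cD_n(\Lambda)$ consisting of $M_n(k)$ points in distinct dyadic cubes of side $2^{-k}$ inside $[0,1)^n$. Let $\mu$ be the uniform probability on $D$. A dyadic cube of side $2^{-j}$, with $0\le j\le k$, has mass at most
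\[
M_n(k-j)/M_n(k)\le C_\varepsilon2^{\varepsilon k}2^{-j}.
\]
For a uniformly random unit vector $\theta$, the event $|\langle u-u',\theta\rangle|\le2^{-k}$ has probability at most $C\min\{1,2^{-k}/|u-u'|\}$. Summing over the dyadic values of $|u-u'|$, we find some $\theta$ with
\[
\mu\otimes\mu\big\{(u,u'):|\langle u-u',\theta\rangle|\le2^{-k}\big\}\le C_\varepsilon'(k+1)2^{(\varepsilon-1)k}.
\]
By Cauchy-Schwarz, the projection of $D$ in the direction $\theta$ meets $\gtrsim_\varepsilon2^{(1-\varepsilon)k}/(k+1)$ dyadic intervals of length $2^{-k}$. This projection belongs to $\cD_1(\Lambda)$ and has diameter at most $\sqrt n$. Letting $k\to\infty$ gives $s_1\ge1-\varepsilon$ for every $\varepsilon>0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem B: Boundedness controls both normals}

Let $\Omega\subset\G$ have locally finite perimeter. We recall De Giorgi's structure theorem \cite[Chapter 15]{Mag}, read in charts. At each point of the reduced boundary $\partial^*\Omega$, the blow-ups of $\Omega$ converge in $L_1^{\mathrm{loc}}$ to a half-space. Up to an $\cH^{d-1}$-null set, $\partial^*\Omega$ is covered by countably many $\mathcal C^1$-hypersurfaces, whose tangent planes agree almost everywhere with the boundaries of these half-spaces. Finally, the derivative of $\chi_\Omega$ is the inner normal times $\cH^{d-1}|_{\partial^*\Omega}$.

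Each $g\in\partial^*\Omega$ thus has two normals $\xi_g,\eta_g\in\fg^*$, defined up to positive scalars by
\begin{equation}\label{eq:normals}
\chi_\Omega\big(g\exp(\varepsilon T)\big)\to\chi_{\xi_g(T)>0},\qquad\chi_\Omega\big(\exp(\varepsilon T)g\big)\to\chi_{\eta_g(T)>0}
\end{equation}
in $L_1^{\mathrm{loc}}(\fg)$ as $\varepsilon\to0^+$. Note that $\xi_g$ is proportional to $\eta_g\circ\Ad_g$.

The next lemma adapts the noncommutative Meyer lemma \cite[Lemma 1.2]{PST}. Fix a basis of $\fg$ with first vector $Z$, and use it to identify $\{\xi\in\fg^*:\xi(Z)=1\}$ with $\R^{d-1}$.

\begin{lem}\label{lem:meyer}
Let $V$ be a symmetric open neighbourhood of $e$ such that $\chi_\Omega(xy^{-1})$ is a Schur multiplier of norm at most $\Lambda$ on $S_p(L_2(V))$. Let $E\subset V\cap\partial^*\Omega$ be a set on which the normals can be normalized by $\xi_g(Z)=\eta_g(Z)=1$. Then $\{\xi_g:g\in E\}$ and $\{\eta_g:g\in E\}$ belong to $\cD_{d-1}(\Lambda)$.
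\end{lem}

\begin{proof}
Let $g_1,\dots,g_r\in E$ and let $B$ be a ball in $\fg$. For small $\varepsilon$, substitute $x=g_j\exp(\varepsilon T)$ and $y=\exp(\varepsilon T')$ with $T,T'\in B$. These maps have absolutely continuous image measures. By \cite[Lemma 1.1]{PST}, the symbol
\[
\big((T,j),T'\big)\mapsto\chi_\Omega\big(g_j\exp(\varepsilon T)\exp(-\varepsilon T')\big)
\]
has Schur multiplier norm at most $\Lambda$. The map $T\mapsto\varepsilon^{-1}\log(\exp(\varepsilon T)\exp(-\varepsilon T'))$ converges to $T-T'$ in $\mathcal C^1$, uniformly in $T'\in B$. So by \eqref{eq:normals} the symbols converge in measure to $\chi_{\xi_{g_j}(T-T')>0}$, and the bound $\Lambda$ passes to the limit. Let $B$ increase to $\fg$. We obtain a Schur multiplier of norm at most $\Lambda$ on $S_p(L_2(\fg),L_2(\fg\times\{1,\dots,r\}))$ with this symbol. This is claim (B) in the proof of \cite[Lemma 1.2]{PST}. It is shown there, by the Fourier-Schur transference of \cite{CS}, that this claim implies \eqref{eq:square} for the directions $\xi_{g_j}$.

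For the other normal, substitute $x=\exp(\varepsilon T)$ and $y=g_j^{-1}\exp(\varepsilon T')$. Then $xy^{-1}=\exp(\varepsilon T)\exp(-\varepsilon T')g_j$, and the limit symbol is $\chi_{\eta_{g_j}(T-T')>0}$. The index $j$ now belongs to the second variable. Transposing and replacing $(T,T')$ by $(-T,-T')$ brings us to the previous situation.
\end{proof}

\subsection{Proof of Theorem B: Noncommutativity needs two dimensions}

Suppose that the set of $g\in\partial^*\Omega$ for which $\ker\xi_g$ is not a subalgebra has positive $\cH^{d-1}$-measure. Then it has a subset $E$ of positive measure inside an oriented $\mathcal C^1$-hypersurface $S$, on which the oriented normals of $\Omega$ and $S$ coincide. Choose a point of $E$ all of whose neighbourhoods meet $E$ in positive measure. After a right translation, which conjugates the hyperplanes $\ker\xi_g$, we may assume that this point is $e$. Put $\xi_0=\xi_e=\eta_e$. There are $X,Y,Z\in\fg$ with
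\[
\xi_0(X)=\xi_0(Y)=0,\qquad\xi_0([X,Y])\neq0,\qquad\xi_0(Z)=1.
\]

For $\eta\in\fg^*$ near $\xi_0$ and $g$ near $e$, define
\[
F(\eta,g)=\Big(\frac{\eta(\Ad_gX)}{\eta(\Ad_gZ)},\frac{\eta(\Ad_gY)}{\eta(\Ad_gZ)}\Big)\in\R^2 .
\]
The differential of $F(\xi_0,\cdot)$ at $e$ is $T\mapsto(\xi_0([T,X]),\xi_0([T,Y]))$. It is invertible on the plane spanned by $X$ and $Y$, and this plane lies in $T_eS=\ker\xi_0$. Choose $\mathcal C^1$-coordinates on $S$ whose first two axes are tangent to $X$ and $Y$ at $e$. Then $F(\eta,\cdot)$ is uniformly bi-Lipschitz in these two coordinates, for $g$ near $e$ and $\eta$ near $\xi_0$. By Fubini's theorem, after shrinking $S$,
\begin{equation}\label{eq:twist}
\cH^{d-1}\big\{g\in S:|F(\eta,g)-w|\le r\big\}\le Cr^2
\end{equation}
for all $w\in\R^2$, all $r>0$ and all $\eta$ near $\xi_0$.

By \cite[Theorem 2.1]{PST}, the Schur multiplier hypothesis of Lemma \ref{lem:meyer} holds for some $V$ and $\Lambda$. The normals of $S$ are continuous. So we may intersect $E$ with a small neighbourhood of $e$ and assume that $E\subset V$, and that $\xi_g,\eta_g$ are close to $\xi_0$ on $E$ once normalized by $\xi_g(Z)=\eta_g(Z)=1$. Since $\xi_g$ is proportional to $\eta_g\circ\Ad_g$, we have
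\begin{equation}\label{eq:relation}
F(\eta_g,g)=\big(\xi_g(X),\xi_g(Y)\big)\qquad\mbox{for } g\in E.
\end{equation}

By Lemmas \ref{lem:meyer} and \ref{lem:dimension}, each of the sets $\{\xi_g:g\in E\}$ and $\{\eta_g:g\in E\}$ is covered by $O(\delta^{-\beta})$ balls of radius $\delta$, with $\beta<1$. Fix one ball from each cover, with centers $\xi$ and $\eta$. If $\xi_g$ and $\eta_g$ lie in these balls, then \eqref{eq:relation} gives
\[
\big|F(\eta,g)-(\xi(X),\xi(Y))\big|\le C\delta.
\]
By \eqref{eq:twist}, such points $g$ form a set of measure $O(\delta^2)$. Summing over pairs of balls, we get $\cH^{d-1}(E)\le C\delta^{2-2\beta}$. Letting $\delta\to0$ contradicts the choice of $E$.

Thus $\ker\xi_g$ is a subalgebra for $\cH^{d-1}$-almost every $g\in\partial^*\Omega$, and so is $\ker\eta_g=\Ad_g(\ker\xi_g)$. In particular $\eta_g(T)=0$ for all $T\in\fn$. The distribution $T\chi_\Omega$ is a measure on $\partial^*\Omega$ with density proportional to $\eta_g(T)$, so it vanishes. Hence $\Omega$ is $\Nn$-invariant, and the proof of Theorem B is complete. \qed

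\end{document}
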